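\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathptmx}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fL}{\mathfrak L}
\newcommand{\K}{\mathbb K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\Tp}{T_{\mathrm{poly}}}
\newcommand{\Dp}{D_{\mathrm{poly}}}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\gr}{gr}
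\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hoch}{Hoch}
\DeclareMathOperator{\Vect}{Vect}

\begin{document}

\title{Quantization of quasi-Poisson manifolds with an invariant connection
and of modified classical dynamical $r$-matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\g$ be a finite dimensional Lie algebra and $Z\in\Lambda^3(\g)^\g$. We construct an
associator $\Phi$, depending only on $(\g,Z)$, such that every quasi-Poisson
$(\g,Z)$-manifold with an invariant connection has a quantization associated to $\Phi$.
This covers all smooth proper actions and so proves the conjecture of Enriquez and Etingof
on principal bundles. It improves a theorem of Halbout, in which the action is free, $Z$
has the form $[r,r]$, and $\g$ has to be deformed. We also classify the star-products
associated to an arbitrary associator, and we quantize momentum maps. It follows that every
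modified classical dynamical $r$-matrix, over any base $\h\subset\g$, has a twist
quantization, which is a second conjecture of Enriquez and Etingof.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

We work over $\K=\mathbb R$ or $\mathbb C$. A manifold $X$ may be smooth, complex analytic,
or a formal disc, and $\cO(X)$ is its algebra of functions. A connection is a linear
connection on $TX$ in the same category. Let $\g$ be a finite dimensional Lie algebra, put
$\fz=\Lambda^3(\g)^\g$ and let $Z\in\fz$. The following notion comes from \cite{AK,AKM}.

\begin{definition}
Let $\g$ act on $X$ through a homomorphism $\gamma:\g\to\Vect(X)$. An invariant bivector
$\pi=\{-,-\}$ makes $X$ a \emph{quasi-Poisson $(\g,Z)$-manifold} if
\begin{equation}\label{jac}
\{\{f_1,f_2\},f_3\}+\{\{f_2,f_3\},f_1\}+\{\{f_3,f_1\},f_2\}=\gamma(Z)(f_1,f_2,f_3),
\end{equation}
where $\gamma(Z)$ is $\gamma^{\otimes3}(Z)$ followed by multiplication.
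\end{definition}

An \emph{associator} for $(\g,Z)$ is an element $\Phi=1+\frac{\hbar^2}{6}Z+O(\hbar^3)$ of
$(U(\g)^{\otimes3})^\g[[\hbar]]$ which becomes $1$ when the counit is applied to any factor,
and which satisfies
\begin{equation}\label{pent}
\Phi^{1,2,34}\Phi^{12,3,4}=\Phi^{2,3,4}\Phi^{1,23,4}\Phi^{1,2,3}.
\end{equation}
Associators exist by \cite[Proposition 3.10]{Dr}.

\begin{definition}[\cite{EE1}]
A \emph{$\Phi$-star-product} on $X$ is an invariant formal bidifferential operator
$m(f_1,f_2)=f_1\star f_2=f_1f_2+O(\hbar)$, with unit $1$, such that
\begin{equation}\label{ass}
m(m\otimes1)=m(1\otimes m)\gamma^{\otimes3}(\Phi).
\end{equation}
It \emph{quantizes} $\pi$ if $f_1\star f_2-f_2\star f_1=\hbar\{f_1,f_2\}+O(\hbar^2)$. Two such
products are \emph{equivalent} if they are intertwined by an invariant formal differential
operator $1+O(\hbar)$.
\end{definition}

Some hypothesis on the action is needed for a quantization to exist, already when $Z=0$
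(\cite{Fr}). Enriquez and Etingof conjectured that it is enough for $X$ to be a principal
bundle under the simply connected group $G$ of $\g$ (\cite[Conjecture 4.6]{EE1}). For $Z=0$,
an invariant connection is enough, by the theorems of Kontsevich and Dolgushev
(\cite{Ko,Do}). The case $X=G$ is the subject of \cite{EK} and \cite{EH}, and manifolds
built by fusion are treated in \cite{LS}. The main theorem of Halbout \cite{Ha1} concerns
principal bundles with $Z=[r,r]$ for some $r\in\Lambda^2(\g)$. Its product is associative in
the category of modules over a deformation $\g_\hbar$ of $\g$.

The closest general result is due to Pridham \cite{Pr}, who quantizes $1$-shifted
coisotropic structures; a quasi-Poisson structure can be read as one on $[X/G]\to BG$
(cf.\ \cite{Sa}). The outcome there is a curved $A_\infty$-deformation with an action, up to
homotopy, of an $E_2$-algebra. Merkulov \cite{Me} proposes another homotopical notion of
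quantization. Neither statement provides a solution of \eqref{ass}. We prove:

\begin{theorem}\label{main}
For every pair $(\g,Z)$ there is an associator $\Phi_Z$ with the following property. Every
quasi-Poisson $(\g,Z)$-manifold which has a $\g$-invariant connection is quantized by a
$\Phi_Z$-star-product.
\end{theorem}

Here $Z$ is arbitrary, stabilizers are allowed, and neither $\g$ nor its action is deformed.
A smooth proper action preserves a Riemannian metric, and hence a connection. So the theorem
proves the conjecture of Enriquez and Etingof for smooth manifolds, which is the setting of
\cite{Ha1}. It also applies to every quasi-Poisson manifold of a compact group. The next
theorem describes what happens for all other associators.

\begin{theorem}\label{class}
For every associator $\Phi$ for $(\g,Z)$ there is a series $Z_\hbar\in Z+\hbar\fz[[\hbar]]$
such that, on every $\g$-manifold $X$ with an invariant connection, there is a bijection
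between
\begin{itemize}
\item equivalence classes of $\Phi$-star-products, and
\item invariant formal bivectors $\pi_\hbar$ satisfying \eqref{jac} with $Z_\hbar$ in place
of $Z$, modulo $\exp(\hbar\Vect(X)^\g[[\hbar]])$.
\end{itemize}
The products corresponding to $\pi_\hbar$ quantize $\pi_\hbar\bmod\hbar$. For $\Phi=\Phi_Z$
one can take $Z_\hbar=Z$.
\end{theorem}

Our construction also quantizes momentum maps (Theorem \ref{ham}). This yields
\cite[Conjecture 4.3]{EE1}; the definitions are recalled in Section \ref{sec:dyn}.

\begin{theorem}\label{dyn}
Let $\h$ be any Lie subalgebra of $\g$. Every modified classical dynamical $r$-matrix for
$(\g,Z)$, formal or defined on an open subset of $\h^*$, has a twist quantization. The
associator can be chosen to depend only on $(\g,Z)$.
\end{theorem}

Earlier results cover formal $r$-matrices with $Z=0$ when $\h$ has an invariant complement
(\cite{Ca}), symplectic ones (\cite{AC}), several explicit families (\cite{EE1,EE2}), and
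abelian $\h$ with an invariant complement when $Z=[r,r]$ (\cite{Ha1}). For $\h=0$ we obtain
a twist quantization of every coboundary Lie bialgebra inside the undeformed algebra
$U(\g)[[\hbar]]$.

\smallskip

As in \cite{Ha1} and \cite{Pr}, the main tool is Tamarkin's $G_\infty$-formality theorem. We
view a quasi-Poisson structure as a $G_\infty$-morphism $\Lambda^{\geq1}(\g)\to\Tp(X)$ whose
source has curvature $Z$, so that no $r$-matrix is needed. We transport this morphism to
$\Dp(X)$ without changing it on $\g$. After gauge fixing, it is determined by a single
invariant product $m$, subject to a single equation. A count of arities shows that this
equation has the form \eqref{ass}, and its Bianchi identity is the pentagon \eqref{pent}. The
compatibility with $\g$ that we impose is a variant of the $\g$-adapted morphisms of
Esposito, Nest, Schnitzer and Tsygan \cite{ENST}, who used them to quantize momentum maps
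when $Z=0$.

\begin{remark}\label{rem:phi}
The associator in Theorem \ref{main} cannot be arbitrary. Let $\g=\K^3$ act on itself by
translations, and take $Z=0$ and $\Phi=\exp(\hbar^3z)$ with $0\ne z\in\Lambda^3(\g)$. An
invariant product is an element of the commutative ring $U(\g)^{\otimes2}[[\hbar]]$, and the
logarithm of \eqref{ass} would make $z$ a coboundary, which it is not. On the other hand, if
$Z\neq0$ spans $\fz$, for instance when $\g$ is complex simple, then $Z_\hbar=s^2Z$ with
$s\in1+\hbar\K[[\hbar]]$. Taking $\pi_\hbar=s\pi$ shows that every associator works in this
case.
\end{remark}

\medskip

Here is the plan.

\noindent - Section \ref{sec:inf} fixes our conventions on $L_\infty$- and
$G_\infty$-structures.

\noindent - Section \ref{sec:tam} states the results of Tamarkin that we use, with a
complement.

\noindent - Section \ref{sec:funct} introduces a resolution, and a functor with values in
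curved $L_\infty$-algebras.

\noindent - Section \ref{sec:def} computes this functor on Hochschild cochains and constructs
the associator.

\noindent - Section \ref{sec:glob} globalizes the local formality morphism and proves
Theorems \ref{main} and \ref{class}.

\noindent - Section \ref{sec:dyn} proves Theorem \ref{dyn}.

\subsection*{Notations}

Superscripts denote coproduct insertions: for example
$\Phi^{12,3,4}=(\Delta\otimes1\otimes1)\Phi$, and $\emptyset$ stands for the counit. Elements
of $\Lambda^k(\g)$ are antisymmetric tensors, polyvector fields are antisymmetric
multiderivations, and $\alt$ is the projector onto antisymmetric elements. A $k$-vector or a
$k$-ary operation has degree $k-1$. Insertion of an operation $q$ into the $i$-th argument of
$p$ is written $p\circ_iq$. If $p$ is a $k$-ary operation on a $\g$-module and
$u\in U(\g)^{\otimes k}$, we put $p\cdot u=p\circ\gamma^{\otimes k}(u)$. We also write
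$\gamma_x=\gamma(x)$. All maps are extended $\K[[\hbar]]$-linearly.

\section{$L_\infty$- and $G_\infty$-structures}\label{sec:inf}

\subsection{Curved $L_\infty$-algebras}

Let $\fa=\fa_{\geq1}\supset\fa_{\geq2}\supset\cdots$ be a graded vector space with a complete
filtration. A curved $L_\infty$-structure on $\fa$ consists of brackets $l_n$, $n\geq0$,
compatible with the filtration. We record them in the series
$R(a)=\sum_n\frac1{n!}l_n(a,\dots,a)$, where $a$ is an element of degree $1$ with coefficients
in an arbitrary graded commutative algebra. A morphism is likewise a series
$f(a)=\sum_{n\geq0}\frac1{n!}f_n(a,\dots,a)$ compatible with the filtrations. If $\sigma$ is
a parameter of degree $-1$, the axioms read
\begin{equation}\label{ax}
R(a+\sigma R(a))=R(a),\qquad f(a+\sigma R(a))=f(a)+\sigma R(f(a)).
\end{equation}
Let $d_a$ be the derivative of $R$ at $a$. The first axiom is the Bianchi identity
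$d_aR(a)=0$. If $R(a)=0$, then $a$ is a \emph{Maurer--Cartan element} and $d_a^2=0$. Gauge
equivalence is generated by the flows $\dot a=d_au$, $u\in\fa^0$. The map $l_1$ induces a
differential $d$ on $\gr\fa$, and we call $f$ a \emph{quasi-isomorphism} if $\gr f_1$ is one.

\begin{lemma}\label{GM}
A quasi-isomorphism $f:\fa\to\fa'$ induces a bijection between gauge classes of
Maurer--Cartan elements.
\end{lemma}

\begin{proof}
When $l_0$, $l_0'$ and $f_0$ vanish, this is contained in \cite[Theorem 1.1]{DR}. If $\fa$ has
a Maurer--Cartan element $a$, twisting by $a$ and $f(a)$ reduces us to that case. It remains
to find such an $a$ when $\fa'$ has a Maurer--Cartan element $b$.

Suppose that $R(a)\in\fa_{\geq n}$ and $f(a)-b\in\fa'_{\geq n}$, as is true for $a=0$, $n=1$.
In $\gr^n$, the axioms \eqref{ax} give $dR(a)=0$ and $f_1R(a)=d(f(a)-b)$. The cone of
$\gr f_1$ is acyclic, so there are $u,v$ in filtration $n$ with $R(a)=-du$ and
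$f(a)-b+f_1u=dv$ in $\gr^n$. Replace $a$ by $a+u$, and $b$ by its gauge transform under $v$.
The assumption now holds for $n+1$, and the elements $a$ converge to a solution of $R(a)=0$.
\end{proof}

\subsection{$G_\infty$-algebras}

We follow \cite{CV}. For a graded vector space $V$, let $\fL(V)$ be the cofree conilpotent Lie
coalgebra on $V$; it is spanned by words with letters in $V$. Then $\cC(V)=S(\fL(V)[1])$ is
the cofree Gerstenhaber coalgebra, with counit $\epsilon$ and projection
$\pr:\cC(V)\to V[1]$. Morphisms into $\cC(V)$, and coderivations along such morphisms, are
determined by their composites with $\pr$. A $G_\infty$-structure on $V$ is a coderivation $Q$
of degree $1$ with $Q^2=0$ and $Q(1)=0$. A $G_\infty$-morphism is a morphism of these
coalgebras which commutes with $Q$ and fixes $1$. An operator $u$ on $V$ extends letter by
letter to a coderivation $\bar u$. The multiplication $v\cdot$ by a letter $v\in V$ is also a
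coderivation.

In all our examples $\fL(V)$ is a differential graded Lie bialgebra, and $Q$ is its
Chevalley--Eilenberg differential, normalized by $Q(e^a)=(da+\frac12[a,a])e^a$. We write $l^p$
and $l^{p,q}$ for the components in $V$ of the differential and the bracket, on words of
lengths $p$ and $q$. For $v\in V$, let $\ad_v$ be the adjoint action on $\fL(V)$, and its
extension to $\cC(V)$. If $v$ is closed of degree $0$, then
\begin{equation}\label{cartan}
[Q,-v\cdot]=\ad_v.
\end{equation}
If $V$ is a Gerstenhaber algebra, the differential of $\fL(V)$ is the Harrison differential,
and $\ad_v=\overline{[v,-]}$ for every $v\in V$.

\section{Tamarkin's morphisms}\label{sec:tam}

\subsection{The local formality theorem}

For a vector space $A$, the space $\Hoch(A)=\bigoplus_{k\geq0}\Hom(A^{\otimes k},A)$ carries
the brace operations, which are signed sums of insertions. The Gerstenhaber bracket satisfies
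$$\tfrac12[m,m]=m\circ_1m-m\circ_2m,\qquad [m,f]=m(f,-)-m(-,f)$$
for a binary operation $m$ and $f\in A$. The bracket and product of polyvector fields are the
antisymmetrizations of the Gerstenhaber bracket and the cup product. Let $\cT$ and $\cD$ be
the spaces of polyvector fields and polydifferential operators of $\K[[t_1,\dots,t_n]]$.

\begin{theorem}[\cite{Ta}, {\cite[Theorem 4.5]{Ha2}}, {\cite[\S\S5, 9, 10]{CV}}]\label{tam}
\leavevmode
\begin{enumerate}
\item For every associative product $m_0$ on $A$, the Lie coalgebra $\fL(\Hoch(A))$ is a
differential graded Lie bialgebra. The $l^{p,q}$ are universal brace polynomials in their
arguments. The $l^p$ are universal brace polynomials in their arguments and $m_0$, linear in
$m_0$. Moreover $l^{1,1}$ is the Gerstenhaber bracket, $l^1=[m_0,-]$, and $l^2$ induces the
cup product in cohomology.
\item For this structure there is a $G_\infty$-morphism $\Psi:\cT\to\cD$ whose linear part is
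the inclusion, and such that
\begin{enumerate}
\item $\pr\Psi(v_1\cdots v_k)=0$ for vector fields $v_i$ and $k\geq2$;
\item $\pr\Psi(v\cdot c)=0$ for a linear vector field $v$ and $c\in\ker\epsilon$.
\end{enumerate}
It extends multilinearly to coefficients in $B[[t_1,\dots,t_n]]$, for a graded commutative
algebra $B$.
\end{enumerate}
\end{theorem}

Part 1 spells out Tamarkin's morphism of operads $G_\infty\to B_\infty$. The dependence on
$m_0$ is forced by degrees: in $B_\infty$ the braces have degree $0$, and the other
generators, which act linearly in $m_0$, have degree $1$ (cf.\ \cite[Lemma 5.2]{CV}).

\subsection{Inner derivations}

Part (a) of the next lemma is known (cf.\ \cite[Proposition 5.5]{CV}). Part (b) is a strict
form of the compatibility with twisting studied in \cite{DW}. One argument gives both.

\begin{lemma}\label{inner}
On $\fL(\Hoch(A))$:
\begin{enumerate}
\item[(a)] $\ad_u=\overline{[u,-]}$ for every unary operation $u$;
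\item[(b)] the differential $d$ equals $\ad_{m_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a) put $v=u$ and $\eta_v=\ad_u-\overline{[u,-]}$. In case (b) put $v=m_0$ and
$\eta_v=d-\ad_{m_0}$. Then $\eta_v$ is a derivation and a coderivation; in case (a) this uses
that $[u,-]$ is a derivation of the braces. The components $\eta^p_v$ are universal brace
polynomials, linear in $v$, and $\eta^1_v=0$.

Suppose that $\eta_v^j=0$ for all $j<p$, all $A$ and all $v$. Then $\eta_v$ kills words of
length $<p$ and equals $\eta_v^p$ on words of length $p$. Let $c$ be a word of length $p$.
Extend its letters, and $v$, $\K[t]$-multilinearly to $A[t]$, and use $tv$ in place of $v$;
note that $tm_0$ is associative. The derivative $\partial_t$ is a unary operation on $A[t]$
which commutes with the letters of $c$. Hence $[\partial_t,c]$ is a sum of words of length
$<p$, and
$$0=\eta_{tv}[\partial_t,c]=[\partial_t,\eta_{tv}c]=[\partial_t,t\,\eta^p_v(c)]=\eta_v^p(c).
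\qedhere$$
\end{proof}

\section{A resolution and a functor}\label{sec:funct}

Fix $\zeta\in\hbar^2\fz[[\hbar]]$. To deal with momentum maps we also fix a finite dimensional
Lie algebra $\h$, and form the direct sum $\fk=\g\oplus\h$. Theorems \ref{main} and
\ref{class} only need $\h=0$.

\subsection{The coalgebra $\cC$}

Let $\Lambda^+=\Lambda^{\geq1}(\g)$, regarded as a Gerstenhaber algebra of left invariant
polyvector fields. Put
$$\cC=\cC(\Lambda^+)\otimes S(\h[1]\oplus\h[2]).$$
The second factor is the Chevalley--Eilenberg coalgebra of the cone $\h\ltimes\h[1]$, with
zero cobracket. We write $x$ for an element of $\fk[1]\subset\cC$, and $\underline y$ for the
copy of $y\in\h$ in $\h[2]$. On $\cC[[\hbar]]$ consider the coderivations
$$\delta=\partial+\partial_{\mathrm{Lie}}+\hbar\kappa+\zeta\cdot,\qquad
I_x=-x\cdot\quad(x\in\fk).$$
Here $\partial$ is the Harrison differential, $\partial_{\mathrm{Lie}}$ comes from the
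brackets of $\fL(\Lambda^+)$ and of the cone, and $\kappa$ is the differential of the cone,
$\kappa\underline y=y$. Since $\zeta$ is invariant, it is central in $\fL(\Lambda^+)$. It is
also closed, and odd in $\cC$. Therefore
$$\delta^2=0,\qquad[\delta,I_x]=\ad_x.$$

We use two more gradings of $\cC$. A letter in $\Lambda^k(\g)$ has \emph{size} $k$ and
\emph{weight} $2k-1$. Elements of $\h[1]\oplus\h[2]$ have size and weight $1$. The coproduct,
the cobracket and $\kappa$ preserve both gradings, and $\partial_{\mathrm{Lie}}$ lowers both
by one. The map $\partial$ preserves the size and raises the weight by one.

Write $\fL(\Lambda^+)=\g\oplus\fL'$, where $\fL'$ is the part of size $\geq2$. Then
$$\cC=S(\fk[1])\otimes(\cS\oplus\cC'),\qquad\text{where }\ \cS=S(\h[2]),\quad
\cC'=S^{\geq1}(\fL'[1])\otimes\cS.$$

\begin{lemma}\label{htpy}
There is a $\fk$-equivariant operator $h$ on $\cC'$, acting on the first factor, such that
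$\partial h+h\partial=1$ and $h^2=0$. It preserves the size and lowers the weight by one.
\end{lemma}

\begin{proof}
In characteristic zero, the Harrison homology of a free graded commutative algebra is its
space of generators. So $(\fL',\partial)$ is acyclic, and so is $S^{\geq1}(\fL'[1])$. In each
size the latter is a finite dimensional complex of rational $GL(\g)$-modules. By complete
reducibility it has a homogeneous equivariant contraction of square zero.
\end{proof}

\subsection{The functor $\fa$}

\begin{definition}
A \emph{$\fk$-algebra} is a $G_\infty$-algebra $V$ with an action $L$ of $\fk$, anticommuting
operators $\iota_x$ of degree $-1$, and elements $\gamma_x\in V^0$. The last two depend
linearly and equivariantly on $x\in\fk$, and we require $\iota_x\gamma_{x'}=0$ and
$$[Q,I_x]=\bar L_x,\qquad\text{where }\ I_x=\bar\iota_x-\gamma_x\cdot .$$
A morphism of $\fk$-algebras is a $G_\infty$-morphism which commutes with the $I_x$, and hence
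with the $\bar L_x$. It is an \emph{equivalence} if its linear part induces a
quasi-isomorphism on $\Hom_\fk(W,-)$ for every finite dimensional $\fk$-module $W$.
\end{definition}

If $\fk$ acts on $X$, then $\Tp(X)$ and $\Dp(X)$ are $\fk$-algebras with $\iota=0$, by
\eqref{cartan} and Lemma \ref{inner}(a). So is $\Hoch(A)$ when $\fk$ acts on $(A,m_0)$ by
derivations.

For a $\fk$-algebra $V$, let $\fa(V)^{j+1}$ be the space of $\fk$-equivariant maps
$\beta:\cC\to V[1][[\hbar]]$ of degree $j$ such that
$$\iota_x\beta=(-1)^j\beta I_x,\qquad\beta(1)\equiv0\bmod\hbar.$$
Such a map is freely determined by its restriction to $\cS\oplus\cC'$, which only has to be
equivariant and to satisfy the second condition. Let $\fs(V)$ be the space of restrictions to
$\cS$. We filter both spaces by giving filtration degree $N+2k$ to the coefficient of
$\hbar^k$ on elements of size $N$.

Let $\theta:\cC\to V[1]$ send $x\in\fk[1]$ to $\gamma_x$ and vanish on the other summands. For
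$\beta\in\fa(V)$ of degree $1$, we use $\alpha=\theta+\beta$ as the variable. Let
$\hat\alpha:\cC\to\cC(V)[[\hbar]]$ be the morphism of coalgebras with $\pr\hat\alpha=\alpha$,
so that $\hat\alpha(1)=e^{\alpha(1)}$. Put
$$R(\alpha)=\pr(Q\hat\alpha-\hat\alpha\delta).$$
In particular
\begin{equation}\label{low}
\begin{split}
R(\alpha)(1)&=l^1\alpha(1)+\tfrac12[\alpha(1),\alpha(1)]-\alpha(\zeta),\\
R(\alpha)(\underline y)&=l^1\alpha(\underline y)+[\alpha(1),\alpha(\underline y)]
-\alpha(\zeta\underline y)-\hbar\alpha(y).
\end{split}
\end{equation}
So if $R(\alpha)=0$, the reductions of $\alpha(1)/\hbar$ and of the $\alpha(\underline y)$
modulo $\hbar$ are cocycles of $V$. We call their cohomology classes the \emph{classical
limit} of $\alpha$.

\begin{proposition}\label{functor}
\leavevmode
\begin{enumerate}
\item $R$ is a curved $L_\infty$-structure on $\fa(V)$. The restriction map
$\gr\fa(V)\to(\gr\fs(V),l^1)$ is a quasi-isomorphism of complexes.
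\item A morphism of $\fk$-algebras $\psi:V\to V'$ induces a morphism
$\psi_*:\fa(V)\to\fa(V')$, $\alpha\mapsto\pr\psi\hat\alpha$. If $\psi$ is an equivalence,
$\psi_*$ is a quasi-isomorphism.
\item The classical limit is gauge invariant, and $\psi_*$ acts on it through the linear part
of $\psi$.
\end{enumerate}
\end{proposition}

\begin{proof}
By comparing projections, we see that the conditions on $\beta$ involving $\fk$ amount to
$$I_x\hat\alpha=\hat\alpha I_x,\qquad\bar L_x\hat\alpha=\hat\alpha\ad_x.$$
The map $\Gamma=Q\hat\alpha-\hat\alpha\delta$ is an equivariant coderivation along
$\hat\alpha$, and
$$I_x\Gamma+\Gamma I_x=[Q,I_x]\hat\alpha-\hat\alpha[\delta,I_x]=0.$$
As $\epsilon\Gamma=0$, applying $\pr$ gives $R(\alpha)\in\fa(V)$. The morphism of coalgebras
attached to $\alpha+\sigma R(\alpha)$ is $\hat\alpha+\sigma\Gamma$. Thus the first axiom in
\eqref{ax} follows from $Q\Gamma+\Gamma\delta=0$. The map $\psi_*$ replaces $\hat\alpha$ by
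$\psi\hat\alpha$ and $\Gamma$ by $\psi\Gamma$. So it preserves the conditions above and
satisfies the second axiom.

The coproduct and the cobracket preserve the size, so all these maps are compatible with the
filtrations. The terms containing $\theta$, $\partial_{\mathrm{Lie}}$ or $\hbar\kappa$ raise
the filtration. So does the term containing $\zeta$, by at least $4-3$. Hence the differential
of $\gr\fa(V)$ is made of $l^1$ and $\partial$ only, and the linear part of $\psi_*$ on $\gr$
is composition with the linear part of $\psi$. Lemma \ref{htpy} contracts the summand
corresponding to $\cC'$. What is left is a sum of shifted complexes $\Hom_\fk(S^j\h,V)$. This
proves 1 and 2.

For 3, differentiate \eqref{low}. Along the gauge flow of $u$, the derivative of $\alpha(1)$
is $l^1u(1)$ modulo $\hbar^2$, and that of $\alpha(\underline y)$ is $l^1u(\underline y)$
modulo $\hbar$. The claim on $\psi_*$ follows from $\hat\alpha(1)=e^{\alpha(1)}$ and
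$\hat\alpha(\underline y)=\alpha(\underline y)e^{\alpha(1)}$.
\end{proof}

\subsection{Polyvector fields}

Let $\fk$ act on $X$. Then $\fs(\Tp(X))$ is a graded Lie algebra under convolution. For
$p$ of degree $1$ in it, put
\begin{equation}\label{Ecl}
E(p)=\tfrac12[p,p]-\gamma(\zeta)\epsilon-\hbar\theta\kappa.
\end{equation}

\begin{proposition}\label{classical}
There is a quasi-isomorphism $(\fs(\Tp(X)),E)\to\fa(\Tp(X))$ whose composite with restriction
to $\cS$ is the identity.
\end{proposition}

\begin{proof}
Let $\alpha_0$ be $\gamma$ on $(\Lambda^+\oplus\h)[1]\subset\cC$ and zero on the other
summands. Extend $p$ by zero and put $\alpha=\alpha_0+p$. The map $\gamma:\Lambda^+\to\Tp(X)$
is a morphism of Gerstenhaber algebras. The values of $p$ are $\g$-invariant, so they commute
with $\gamma(\Lambda^+)$. Therefore $R(\alpha)$ vanishes on $\cC'$, and on $\cS$ it equals
$E(p)$. So $E$ is a curved $L_\infty$-structure and $p\mapsto\alpha$ is a morphism. It is a
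quasi-isomorphism by Proposition \ref{functor}(1).
\end{proof}

\section{Deformed structures on Hochschild cochains}\label{sec:def}

In this section $A$ is a $\fk$-module with an invariant associative product $m_0$, possibly
zero. Let $V\subset\Hoch(A)$ be a graded subspace which is stable under the braces and
contains $m_0$ and the $\gamma_x$. Since $\iota=0$, the elements of $\fa(V)$ vanish on
$\fk\cdot\cC$.

\subsection{Gauge fixing}

The next proposition is Kuranishi's construction, in the form used for homotopy transfer
(cf.\ \cite{Ge}). We give the proof because we need the shape of the formulas.

\begin{proposition}\label{kur}
For $\nu\in\fs(V)$ of degree $1$ there is a unique $\alpha=K(\nu)\in\theta+\fa(V)$ such that
\begin{equation}\label{gauge}
\alpha|_\cS=\nu,\qquad\alpha h=0,\qquad R(\alpha)h=0.
\end{equation}
Put $E(\nu)=R(K(\nu))|_\cS$ and $m=m_0+\nu(1)$.
\begin{enumerate}
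\item $E$ is a curved $L_\infty$-structure on $\fs(V)$, and $K:\fs(V)\to\fa(V)$ is a
quasi-isomorphism.
\item For an invariant unary operation $u$, we have $d_\nu u=[m_0\epsilon+\nu,u]$.
\item If $\h=0$, each value of $K(\nu)$ on $\cC'$ is a formal power series in $\zeta$. Its
coefficients are brace polynomials in $m$ and the $\gamma_x$, independent of $A$ and $m_0$.
\item Let $E^0$ and $d^0$ refer to the case $\h=0$. Then
$$E(\nu)(1)=E^0(\nu(1)),\qquad
E(\nu)(\underline y)=d^0_{\nu(1)}\nu(\underline y)-\hbar\gamma_y.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tilde\alpha$ be the component of $\hat\alpha$ in $\fL(V)[1]$. By Lemma \ref{inner}(b),
$R(\alpha)=-\alpha\partial+R_+(\alpha)$ with
\begin{equation}\label{Rplus}
R_+(\alpha)=\tfrac12\pr[m_0\epsilon+\tilde\alpha,\,m_0\epsilon+\tilde\alpha]
-\alpha\circ(\partial_{\mathrm{Lie}}+\hbar\kappa+\zeta\cdot),
\end{equation}
where the bracket is the convolution bracket. The value of $m_0\epsilon+\tilde\alpha$ at $1$
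is $m$. Its value on an element $c$ of positive weight is obtained by applying $\alpha$ to the
iterated cobrackets of $c$, all of whose tensor factors have positive weight. So $m_0$ and
$\alpha(1)$ enter \eqref{Rplus} only through their sum $m$.

By Lemma \ref{htpy}, the last two conditions in \eqref{gauge} are equivalent to
\begin{equation}\label{rec}
\alpha|_{\cC'}=R_+(\alpha)h.
\end{equation}
Now $h$ lowers the weight by one, while $\zeta$ has weight $5$ and is divisible by $\hbar^2$.
So \eqref{rec} determines the coefficient of $\hbar^k$ on elements of weight $w$ by induction
on $w+3k$. Each step preserves equivariance and is compatible with the filtration. This gives
existence, uniqueness and 3, with coefficients in any graded commutative algebra.

The map $\alpha$ vanishes on $\kappa\cC'$. So the recursion for general $\h$ is the recursion
for $\h=0$, with scalars extended to the algebra dual to $\cS$. With \eqref{low}, this gives 4.

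By the Bianchi identity, $\alpha+\sigma R(\alpha)$ satisfies \eqref{gauge} for
$\nu+\sigma E(\nu)$. By uniqueness,
$$K(\nu+\sigma E(\nu))=K(\nu)+\sigma R(K(\nu)),\qquad\text{hence}\quad
E(\nu+\sigma E(\nu))=E(\nu).$$
These are the axioms \eqref{ax} for $K$ and $E$. Since $K$ is a section of the restriction
map, it is a quasi-isomorphism by Proposition \ref{functor}(1).

Finally let $\sigma'$ be a parameter of degree $1$. By \eqref{Rplus} and Lemma
\ref{inner}(a),
$$R(\alpha+\sigma'u\epsilon)=R(\alpha)+[m_0\epsilon+\alpha,\sigma'u].$$
The right side vanishes on the image of $h$. So
$K(\nu+\sigma'u\epsilon)=\alpha+\sigma'u\epsilon$, and 2 follows.
\end{proof}

\subsection{The associator}

\begin{proposition}\label{assoc}
There are formal power series $\Phi(\zeta)$ and $\Theta(\zeta)$ on $\fz$, with constant term
$1$ and coefficients in $(U(\g)^{\otimes3})^\g$, such that for all $A$, $m_0$ and all
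invariant products $m\equiv m_0\bmod\hbar$,
\begin{equation}\label{E}
E^0(m-m_0)=\big(m\circ_1m-(m\circ_2m)\cdot\Phi(\zeta)\big)\cdot\Theta(\zeta).
\end{equation}
The series $\Phi(\zeta)$ satisfies \eqref{pent}, and its linear term $\phi(\zeta)$ satisfies
$\alt\phi(\zeta)=\zeta$.
\end{proposition}

\begin{proof}
Take $\h=0$, $\nu=m-m_0$ and $\alpha=K(\nu)$. By \eqref{low},
$$E^0(\nu)=m\circ_1m-m\circ_2m-\alpha(\zeta).$$
The operation $\alpha(\zeta)$ is ternary, and by Proposition \ref{kur}(3) it is built from $m$
and the unary operations $\gamma_x$. So each of its terms contains $m$ exactly twice. As $m$
is invariant, all the $\gamma_x$ can be moved to the inputs. This gives
$$\alpha(\zeta)=(m\circ_1m)\cdot a+(m\circ_2m)\cdot b,$$
where $a,b$ are universal series in $\zeta$ without constant term, with coefficients in
$U(\g)^{\otimes3}$. So \eqref{E} holds with $\Theta=1-a$ and $\Phi=(1+b)(1-a)^{-1}$.

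To study these series, let $A$ be the free nonassociative algebra on the $\g$-module $U(\g)$.
Take $m_0=0$ and let $m$ be $\hbar$ times the product of $A$. If $T$ runs over the bracketings
of $k$ arguments by $m$, then $\sum_TT\cdot u_T=0$ implies that all
$u_T\in U(\g)^{\otimes k}[[\hbar]]$ vanish, as we see by evaluating on $(1,\dots,1)$. In
particular, the invariance of $\alpha(\zeta)$ implies that of $a$ and $b$.

Let $e$ be an invariant ternary operation. By the same count of arities, $d^0_\nu e$ is the
sum of $[m,e]$ and of terms of positive order in $\zeta$, each containing $m$ once and $e$
once. So it is a sum of the five composites $e\circ_im$ and $m\circ_je$, each multiplied on
the right by an element of $U(\g)^{\otimes4}[[\hbar]]$ congruent to $\pm1$ modulo $\hbar$. Put
$q=m\circ_1m-(m\circ_2m)\cdot\Phi$. The Bianchi identity $d^0_\nu E^0(\nu)=0$ now reads
$\sum_iq_i\cdot u_i=0$, where the $u_i$ are invertible and
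\begin{align*}
q_1&=q\circ_1m=((12)3)4-(12)(34)\cdot\Phi^{12,3,4},\\
q_2&=q\circ_3m=(12)(34)-1(2(34))\cdot\Phi^{1,2,34},\\
q_3&=m\circ_1q=((12)3)4-(1(23))4\cdot\Phi^{1,2,3},\\
q_4&=q\circ_2m=(1(23))4-1((23)4)\cdot\Phi^{1,23,4},\\
q_5&=m\circ_2q=1((23)4)-1(2(34))\cdot\Phi^{2,3,4}.
\end{align*}
The coefficient of each bracketing must vanish. Four of these conditions give
$$u_2=\Phi^{12,3,4}u_1,\quad u_3=-u_1,\quad u_4=\Phi^{1,2,3}u_3,\quad u_5=\Phi^{1,23,4}u_4.$$
The fifth is $\Phi^{1,2,34}u_2+\Phi^{2,3,4}u_5=0$. Cancelling $u_1$, we get \eqref{pent}.

For the linear term, take $V=\Dp(G)$, with $\g$ acting by left invariant vector fields, and
take $\zeta=0$, $\nu=0$. Then $E^0(0)=0$, so $K(0)$ defines a $G_\infty$-morphism
$\Lambda^+\to\Dp(G)$. Its linear part followed by $\alt$ is a multiplicative map
$\Lambda^+\to\Tp(G)$. This map agrees with $\gamma$ on $\g$, and hence everywhere. On the
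other hand $K(0)(z)=(m_0\circ_1m_0)\cdot\phi(z)$ for $z\in\fz$, because $\phi$ is the linear
term of $a+b$. So $\alt\phi(z)=z$.
\end{proof}

\subsection{Twists}

By an \emph{invariant twist} we mean an element $F\in1+\hbar^2(U(\g)^{\otimes2})^\g[[\hbar]]$.
Put
$$\Phi^F=(F^{1,23}F^{2,3})^{-1}\,\Phi\,F^{12,3}F^{1,2}.$$
Twisting preserves \eqref{pent}. An invariant product $m$ satisfies \eqref{ass} for $\Phi$ if
and only if $m\cdot F$ satisfies it for $\Phi^F$. Recall from \cite{Dr} that $\alt$ identifies
the cohomology of the invariant coHochschild complex $(U(\g)^{\otimes\bullet})^\g$ with
$\Lambda^\bullet(\g)^\g$. The linearization of \eqref{pent} is the cocycle condition, and
changing $F$ at order $\hbar^k$ changes $\Phi^F$ at that order by an arbitrary invariant
coboundary.

\begin{lemma}\label{twist}
\leavevmode
\begin{enumerate}
\item There is an invariant twist $F$ such that $\Phi_Z=\Phi(\hbar^2Z/6)^F$ is an associator
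for $(\g,Z)$.
\item Every associator for $(\g,Z)$ has the form $\Phi(\hbar^2Z_\hbar/6)^F$, with
$Z_\hbar\in Z+\hbar\fz[[\hbar]]$ and $F$ an invariant twist.
\end{enumerate}
\end{lemma}

\begin{proof}
1. The invariant cocycle $\phi(Z)$ is cohomologous to $Z$. So after a first twist we have
$\Phi=1+\hbar^2Z/6+O(\hbar^3)$. Applying the counit to all factors of \eqref{pent} gives
$\Phi^{\emptyset,\emptyset,\emptyset}=1$. Applying it to the two middle factors gives
$\Phi^{1,\emptyset,2}=a\otimes b$, where $a=\Phi^{1,\emptyset,\emptyset}$ and
$b=\Phi^{\emptyset,\emptyset,1}$ are central and equal to $1$ modulo $\hbar^3$. Twisting by
$a^{-1}\otimes b$ makes $\Phi^{1,\emptyset,2}=1$. The other two counit identities follow by
applying the counit to the second or the third factor of \eqref{pent}.

2. Suppose that $\Phi\equiv\Phi(\zeta)^F\bmod\hbar^k$, as is true for $k=2$, $\zeta=0$, $F=1$.
The coefficient of $\hbar^k$ in the difference is an invariant cocycle. If $z$ is its
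antisymmetrization, it differs from $\phi(z)$ by an invariant coboundary. Adding $\hbar^kz$ to
$\zeta$ and changing $F$ at order $\hbar^k$, we get the congruence modulo $\hbar^{k+1}$. At
the first step $z=Z/6$.
\end{proof}

\subsection{Maurer--Cartan elements}

Let $\star$ be a $\fk$-invariant product on $A[[\hbar]]$. A \emph{quantum momentum map} is a
$\fk$-equivariant linear map $\hat\mu:\h\to A[[\hbar]]$ such that
$$\hat\mu_y\star f-f\star\hat\mu_y=\hbar\gamma_yf\qquad(y\in\h,\ f\in A).$$
Equivariance implies that the $\hat\mu_y$ are $\g$-invariant.

\begin{proposition}\label{quantum}
Suppose that $\Phi=\Phi(\zeta)^F$ is an associator. There is a constant
$c\in1+\hbar\K[[\hbar]]$ such that the formulas
$$\star=(m_0+\nu(1))\cdot F,\qquad\hat\mu_y=c\,\nu(\underline y)$$
identify the Maurer--Cartan elements of $\fs(V)$ with the pairs in $V[[\hbar]]$ consisting of
a $\fk$-invariant deformation $\star$ of $m_0$ satisfying \eqref{ass} and a quantum momentum
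map. Gauge equivalence is conjugation by $\exp(\hbar(V^0)^\fk[[\hbar]])$.
\end{proposition}

\begin{proof}
Since $V$ lies in degrees $\geq-1$, the only components of $\nu$ and of $E(\nu)$ are those at
$1$ and at the $\underline y$. For the same reason $\fs(V)^0=\hbar(V^0)^\fk[[\hbar]]$. In view
of Proposition \ref{kur}(2),(4) and \eqref{E}, it is enough to show that
$$d^0_{\nu(1)}f=c\,(f\star-\ -\ -\star f)$$
for $\g$-invariant $f\in A$.

By Proposition \ref{kur}(3), the unary operation $D=d^0_{\nu(1)}f$ is built from $m$, the
$\gamma_x$ and one copy of $f$. So each of its terms contains $m$ once, and
$$Dv=f\star(av)-(bv)\star f$$
for universal elements $a,b\in1+\hbar U(\g)[[\hbar]]$. If $\star$ satisfies \eqref{ass}, then
$d^0_{\nu(1)}$ has square zero. By Proposition \ref{kur}(2), the invariant operator $D$ is
then a derivation of $m$, and hence of $\star$.

Apply this to the tensor algebra of $\K f\oplus U(\g)$, formed in the monoidal category of
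$(U(\g)[[\hbar]],\Phi)$-modules. It is a deformation of the usual tensor algebra which
satisfies \eqref{ass}. By the counit identities, $\Phi$ acts trivially on triples containing
$f$. Let $v=1\in U(\g)$. The component of $D(v\star v)=Dv\star v+v\star Dv$ in
$U(\g)\otimes f\otimes U(\g)$ gives $b\otimes1=1\otimes a$. So $a$ and $b$ are the same scalar
$c$.
\end{proof}

\section{Globalization and proof of Theorems \ref{main} and \ref{class}}\label{sec:glob}

\subsection{Globalization}

Let $\fk$ act on $X$, preserving a connection, and let $n=\dim X$. We use Fedosov resolutions
as in \cite{Do} and \cite{CV}. What has to be added is their compatibility with the operators
$I_x$.

\begin{proposition}\label{glob}
There are equivalences of $\fk$-algebras
$$\Tp(X)\xrightarrow{\ \tau\ }\Omega(\cT)\xrightarrow{\ \Psi_\omega\ }\Omega(\cD)
\xleftarrow{\ \tau\ }\Dp(X).$$
The resulting isomorphism $H(\Dp(X))\to\Tp(X)$ is $\alt$.
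\end{proposition}

\begin{proof}
Let $P$ be the frame bundle of $X$. Through the exponential map of the connection, a frame
gives formal coordinates $t_1,\dots,t_n$ on $X$. Taylor expansion in these coordinates sends a
polyvector field or polydifferential operator $v$ to a $GL_n$-equivariant function $\tau(v)$
on $P$, with values in $\cT$ or $\cD$. There is a unique one-form $\omega$ on $P$, with values
in formal vector fields, such that $(d+\omega)\tau(f)=0$ for all local functions $f$. It is
flat and $GL_n$-equivariant, and its values on vertical vectors are linear vector fields.

Extend the structures of Theorem \ref{tam} multilinearly to forms on $P$, and add the de Rham
differential. Call the resulting codifferentials $Q_0$. Now twist by $\omega$
(\cite[\S6.2]{CV}):
$$Q=e^{-\omega}Q_0e^{\omega},\qquad\Psi_\omega=e^{-\omega}\Psi e^{\omega}.$$
The components are finite sums because $\omega$ is a one-form. The same $\omega$ occurs on both
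sides of $\Psi$ by Theorem \ref{tam}(2a). By Lemma \ref{inner}(a), twisting changes the
$G_\infty$-structures only by replacing $d$ with $d+[\omega,-]$.

Let $\Omega(\cT)$ and $\Omega(\cD)$ be the subalgebras of horizontal $GL_n$-equivariant forms.
The maps $\tau$ are strict $G_\infty$-morphisms into them. By Theorem \ref{tam}(2b),
$\Psi_\omega$ preserves horizontality. By the same property and \eqref{cartan}, $\Psi$
commutes with $\mathfrak{gl}_n$, and hence with the connected algebraic group $GL_n$. So
$\Psi_\omega$ restricts to these subalgebras.

Lift the vector fields $\gamma_x$ to $P$, and let $\iota_x$ and $L_x$ be the corresponding
contractions and Lie derivatives. The connection is invariant, so $\tau$ is $\fk$-equivariant
and $L_x\omega=0$. Contracting the equation $(d+\omega)\tau(f)=0$ with the lift of $\gamma_x$
gives
$$\iota_x\omega=-\tau(\gamma_x),\qquad\text{and therefore}\quad
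I_x:=\bar\iota_x-\tau(\gamma_x)\cdot\;=\;e^{-\omega}\,\bar\iota_x\,e^{\omega}.$$
Before twisting, multilinearity over forms gives $[Q_0,\bar\iota_x]=\bar L_x$ and
$\Psi\bar\iota_x=\bar\iota_x\Psi$. Conjugating by $e^\omega$, we get
$$[Q,I_x]=\bar L_x,\qquad\Psi_\omega I_x=I_x\Psi_\omega.$$
So $L_x$, $\iota_x$ and $\tau(\gamma_x)$ make $\Omega(\cT)$ and $\Omega(\cD)$ into
$\fk$-algebras, and $\Psi_\omega$ is a morphism of $\fk$-algebras. The maps $\tau$ are
morphisms too, because $\iota_x\tau=0$.

The differential $d+[\omega,-]$ is the Koszul differential
$-\sum_idx_i\,\partial/\partial t_i$ plus terms which do not lower the order of the
coefficients in $t$. The perturbed Koszul homotopy contracts this complex onto the image of
$\tau$ (cf.\ \cite{Do}). It is built from the connection alone, so it commutes with $\fk$. As
the form degree is bounded, $\tau$ remains a quasi-isomorphism on each $\Hom_\fk(W,-)$ when
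the Hochschild differential is added. So the maps $\tau$ are equivalences.

For $\Psi_\omega$, filter by the form degree. The associated graded of the linear part is
induced by the inclusion $\cT\subset\cD$. This inclusion is a homotopy equivalence through
maps which are $GL_n$-equivariant and linear over $\K[[t_1,\dots,t_n]]$. These maps act on
forms and commute with $\fk$. So $\Psi_\omega$ is an equivalence.

Finally, consider the map on $\Omega(\cD)$ which antisymmetrizes the component of form degree
$0$. It kills coboundaries. It sends $\tau(w)$ to $\tau(\alt w)$ for $w\in\Dp(X)$, and it
sends the image of $v\in\Tp(X)$ to $\tau(v)$. This proves the last assertion.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{class}}

A \emph{momentum map} for a $\fk$-invariant formal bivector $\pi_\hbar$ is a
$\fk$-equivariant linear map $\mu:\h\to\cO(X)[[\hbar]]$ with $\pi_\hbar(\mu_y,-)=\gamma_y$.

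\begin{theorem}\label{ham}
Let $\Phi=\Phi(\hbar^2Z_\hbar/6)^F$ be an associator, and let $\fk=\g\oplus\h$ act on $X$,
preserving a connection. There is a bijection between
\begin{enumerate}
\item pairs $(\pi_\hbar,\mu)$, where $\pi_\hbar$ is a $\fk$-invariant formal bivector
satisfying \eqref{jac} for $Z_\hbar$ and $\mu$ is a momentum map, modulo
$\exp(\hbar\Vect(X)^\fk[[\hbar]])$;
\item pairs $(\star,\hat\mu)$, where $\star$ is a $\fk$-invariant $\Phi$-star-product and
$\hat\mu$ is a quantum momentum map, modulo $\fk$-invariant equivalences.
\end{enumerate}
For corresponding pairs, $\star$ quantizes $\pi_\hbar\bmod\hbar$, and
$\hat\mu\equiv\mu\bmod\hbar$.
\end{theorem}

\begin{proof}
Take $\zeta=\hbar^2Z_\hbar/6$. Propositions \ref{functor}, \ref{classical}, \ref{kur} and
\ref{glob} give quasi-isomorphisms
\begin{multline*}
\fs(\Tp(X))\to\fa(\Tp(X))\to\fa(\Omega(\cT))\\
\to\fa(\Omega(\cD))\leftarrow\fa(\Dp(X))\leftarrow\fs(\Dp(X)).
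\end{multline*}
By Lemma \ref{GM}, the two ends have the same gauge classes of Maurer--Cartan elements.

At the left end, write $p(1)=\frac\hbar2\pi_\hbar$ and $p(\underline y)=\mu_y$. For a bivector
$\pi$, the trivector $\frac12[\pi,\pi]=\alt(\pi\circ_1\pi-\pi\circ_2\pi)$ is $\frac23$ times
the left side of \eqref{jac}. So the vanishing of \eqref{Ecl} says exactly that
$(\pi_\hbar,\mu)$ is a pair as in 1.

At the right end, Proposition \ref{quantum} gives the pairs in 2, except that $1$ need not be
the unit. By the counit identities, $\star$ is associative whenever one argument is
$\g$-invariant. In particular $\cO(X)^\fk[[\hbar]]$ is an associative subalgebra, and $1$
lifts to an idempotent $e$ in it. Left and right multiplication by $e$ are invertible
idempotent operators on $\cO(X)[[\hbar]]$, so $e$ is a unit. Pointwise multiplication by $e$
is then an invariant equivalence with a product whose unit is $1$. So the unit condition does
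not change the set of classes.

The last assertion follows from Proposition \ref{functor}(3), the last assertion of
Proposition \ref{glob}, and the congruences $F\equiv1\bmod\hbar^2$ and $c\equiv1\bmod\hbar$.
\end{proof}

Now take $\h=0$. Theorem \ref{class} follows from Theorem \ref{ham} and Lemma \ref{twist}. For
Theorem \ref{main}, use the associator $\Phi_Z$ of Lemma \ref{twist}(1) and
$\pi_\hbar=\pi$.\qed

\section{Twist quantization of modified dynamical $r$-matrices}\label{sec:dyn}

Let $\h\subset\g$ be a Lie subalgebra with basis $(h_i)$, and let $\lambda_i$ be the
corresponding coordinates on $\h^*$. Let $Y$ be an open subset of $\h^*$, or the formal
neighbourhood of $0$. A \emph{modified classical dynamical $r$-matrix} for $(\g,Z)$ is an
$\h$-equivariant map $\rho:Y\to\Lambda^2(\g)$ such that
\begin{multline*}
[\rho^{1,2},\rho^{1,3}]+[\rho^{1,2},\rho^{2,3}]+[\rho^{1,3},\rho^{2,3}]\\
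-\sum_i\Big(h_i^1\frac{\partial\rho^{2,3}}{\partial\lambda_i}
-h_i^2\frac{\partial\rho^{1,3}}{\partial\lambda_i}
+h_i^3\frac{\partial\rho^{1,2}}{\partial\lambda_i}\Big)=Z.
\end{multline*}
Let $*$ be the PBW star-product on $Y$. It is obtained, by symmetrization, from the enveloping
algebra of $\h$ with bracket $\hbar[-,-]$. For $f\in\cO(Y)$ put
$$f(\lambda+\hbar h)=\sum_{k\geq0}\frac{\hbar^k}{k!}\sum_{i_1,\dots,i_k}
\frac{\partial^kf}{\partial\lambda_{i_1}\cdots\partial\lambda_{i_k}}\otimes
h_{i_1}\cdots h_{i_k}.$$
Following \cite{Xu,EE1}, a \emph{twist quantization} of $\rho$ consists of an associator
$\Phi'$ for $(\g,Z)$ and an $\h$-invariant element $J=1+\hbar j+O(\hbar^2)$ of
$(\cO(Y)\otimes U(\g)^{\otimes2})[[\hbar]]$, such that $j-j^{2,1}=\rho$ and
\begin{equation}\label{dte}
J^{12,3}(\lambda)*J^{1,2}(\lambda+\hbar h^3)=(\Phi')^{-1}J^{1,23}(\lambda)*J^{2,3}(\lambda).
\end{equation}

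The passage from star-products on $Y\times G$ to twists is due to Xu \cite{Xu} and to Alekseev
and Calaque \cite{AC}. We go through it because our quantum momentum map need not equal the
classical one.

\begin{proof}[Proof of Theorem \ref{dyn}]
Let $X=Y\times G$; in the formal case, replace $G$ by the formal neighbourhood of its unit. Let
$\gamma_x$ be minus the right invariant vector field of $x\in\g$. For $u\in U(\g)^{\otimes k}$,
let $\vec u$ be the corresponding left invariant $k$-differential operator on $G$. For
$y,y'\in\h\subset\cO(Y)$ and $\psi,\psi'\in\cO(G)$, put
$$\{y,y'\}=[y,y'],\qquad\{y,\psi\}=\vec y\,\psi,\qquad\{\psi,\psi'\}=\vec\rho\,(\psi,\psi').$$
This makes $X$ a quasi-Poisson $(\g,Z)$-manifold (\cite[\S2.4]{EE1}).

The functions $y$ are $\g$-invariant. By \eqref{jac}, the vector fields $\{y,-\}$ therefore
define an action of a separate copy of $\h$, which commutes with $\g$ and preserves the
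bracket. It has the momentum map $\mu_y=y$. This action is linear on $Y$ and by right
translations on $G$. Take the flat connection on $Y$, and on $G$ the connection for which left
invariant vector fields are parallel. The latter is invariant under both left and right
translations, so the product connection is $\fk$-invariant. Theorem \ref{ham} gives a
$\fk$-invariant $\Phi_Z$-star-product $\star$ quantizing the bracket, and a quantum momentum
map $\hat\mu_y=y+O(\hbar)\in\cO(Y)[[\hbar]]$. Recall that $\star$ is associative whenever one
argument lies in $\cO(Y)$.

By equivariance, the commutator of $\hat\mu_y$ and $\hat\mu_{y'}$ is $\hbar\hat\mu_{[y,y']}$.
So $M(y^k)=\hat\mu_y^{\star k}$ defines an $\h$-equivariant homomorphism $M$ from polynomials
with the product $*$ to $(\cO(Y)[[\hbar]],\star)$. We claim that $M$ is a formal differential
operator $1+O(\hbar)$. Write left multiplication by $\hat\mu_y$ on $\cO(Y)[[\hbar]]$ as
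$y+\hbar D_y$, where $D_y$ is a formal differential operator depending linearly on $y$. The
series $a(s)=e^{-sy}M(e^{sy})$ in a formal variable $s$ satisfies
$$\frac{da}{ds}=\hbar\,(e^{-sy}D_ye^{sy})\,a,\qquad a(0)=1.$$
By induction, its coefficient of $\hbar^k$ is a polynomial in $sy\in\h$ with coefficients in
$\cO(Y)$. These polynomials form the symbol of $M$, which proves the claim. Differential
operators are determined by their values on polynomials, so $M$ is an equivariant homomorphism
on all of $\cO(Y)[[\hbar]]$.

The formula $T(\psi f)=\psi\star M(f)$, for $\psi\in\cO(G)$ and $f\in\cO(Y)$, now defines a
$\fk$-invariant formal differential operator $T=1+O(\hbar)$ on $X$. Transporting $\star$ by
$T$, we may assume that
$$\psi\star f=\psi f,\qquad f\star f'=f*f',\qquad y\star\psi=\psi\star y+\hbar\vec y\,\psi.$$
Iterating the last relation gives
$f\star\psi=\overrightarrow{f(\lambda+\hbar h)}\,\psi$, first for $f=y^k$ and then for all
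$f$. By $\g$-invariance, $\psi\star\psi'=\vec J(\psi,\psi')$ for a unique
$J=1+\hbar j+O(\hbar^2)$. This element is $\h$-invariant because $\star$ is, and
$j-j^{2,1}=\rho$. For $\psi_1,\psi_2,\psi_3\in\cO(G)$, the rules above show that
$(\psi_1\star\psi_2)\star\psi_3$ and $\psi_1\star(\psi_2\star\psi_3)$ are given by the left
invariant operators attached to
$$J^{12,3}(\lambda)*J^{1,2}(\lambda+\hbar h^3)\qquad\text{and}\qquad
J^{1,23}(\lambda)*J^{2,3}(\lambda).$$

Let $\Phi^\dagger$ be the image of $\Phi_Z$ under the antipode in each factor. The operator
$\gamma^{\otimes3}(\Phi_Z)$ followed by multiplication is left invariant, because $\Phi_Z$ is
invariant. Evaluating at the unit of $G$ shows that it is the operator attached to
$\Phi^\dagger$. Since the $\gamma_x$ commute with left invariant operators, \eqref{ass}
becomes \eqref{dte} with $\Phi'=(\Phi^\dagger)^{-1}$. The map $u\mapsto(u^\dagger)^{-1}$ is
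multiplicative and commutes with coproduct insertions, and $Z^\dagger=-Z$. So $\Phi'$ is an
associator for $(\g,Z)$, and it does not depend on $\h$ or $\rho$.
\end{proof}

\begin{remark}
To pass from a twist to a quantum dynamical $R$-matrix by \cite[Theorem 4.2]{EE1}, one needs an
associator which also satisfies the hexagon equations. We do not claim this for $\Phi'$ in
general. If $Z=0$, one can take $\Phi'=1$. If $Z\neq0$ spans $\fz$, the proof works for any
prescribed associator: use $(s\pi,s^{-1}\mu)$, with $s$ as in Remark \ref{rem:phi}.
\end{remark}

\end{document}
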